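\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist{leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\M{{\mathbb M}}
\def\LL{{\mathbb L}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\J{{\mathcal J}}
\def\Q{{\mathcal Q}}
\def\V{{\mathcal V}}
\def\h{{\mathfrak h}}
\def\dd{\,\mathrm{d}}
\def\supp{\mathop{\mathrm{supp}}\nolimits}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\dG}{\mathrm{d}\Gamma}

\title{Interacting Fermions in the Continuum:\\ stability of the spectral gap and quantization of the Hall conductance}
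\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider fermions on a large torus, described by a magnetic Schr\"odinger operator with the Fermi energy in a spectral gap. We prove that a weak, superstable pair interaction leaves the ground state unique and gapped, uniformly in the volume. There is no ultraviolet cutoff and no projection onto finitely many bands. The pair potential may have a Coulomb singularity and may decay like any integrable power.

In two dimensions we also prove that the Hall conductance, without averaging over fluxes, equals the Chern number of the non-interacting system up to an error exponentially small in the side length.

The proofs rest on a Parseval frame in which the Hamiltonian becomes a small perturbation of a lattice model with a product ground state.
\end{abstract}

\tableofcontents

\section{Introduction}

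Niu, Thouless, and Wu \cite{NTW} and Avron and Seiler \cite{AS} explained in 1985 why the Hall conductance of interacting electrons is an integer. Their argument needs a unique ground state separated from the rest of the spectrum, and it concerns an average over two auxiliary fluxes. It leaves two tasks: to prove that there is a gap which survives in large volumes, and to remove the average.

Both have been carried out on lattices. Hastings and Michalakis \cite{HM} removed the average assuming a gap, see also \cite{BBDF}. Giuliani, Mastropietro, and Porta \cite{GMP} proved that weak interactions do not change the Hall conductivity. Stability of the gap is due to Hastings \cite{Hastings} and De Roeck and Salmhofer \cite{DS}, see also \cite{Koma} and the recent study of the Hofstadter model \cite{MMMTW}. The related results in the continuum regularize the model. The expansion for insulators in \cite{FKT} has an ultraviolet cutoff, and the Lieb-Robinson bounds in \cite{GNRS,HLS,BDN} require smeared interactions. For the many-body Schr\"odinger operator itself the two problems have, to our knowledge, remained open, even for filled Landau levels. The difficulty is that a bounded region can hold arbitrarily many particles with arbitrarily large momenta.

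Here we solve both problems for weak interactions with integrable decay. Our starting point is the method of Cornean and Thorn \cite{CT}, which goes back to Cornean, Helffer, and Purice \cite{CHP}: expand in a Parseval frame built from a quadratic partition of unity, and replace magnetic operators by matrices with off-diagonal decay. Localized frames were applied to many-body dynamics by Bachmann and De Nittis \cite{BDN}. What we exploit is that a frame is redundant, so an operator is represented by many different matrices. For wide windows, one of them is almost diagonal. This works also when the Hall conductance rules out a well localized orthonormal basis of the occupied states \cite{MMP}. It replaces the doubling of the system used in \cite{Hastings}.

To treat the resulting lattice model we use Yarotsky's idea \cite{Yarotsky} of slicing the semigroup and estimating each slice with the Schwarz lemma. His theorem does not apply directly, since our model is fermionic, has power-law tails, and has an interaction which for $d\geq3$ is not bounded relative to the kinetic energy. We therefore give the whole expansion.

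\paragraph{Outline:} Section \ref{sec:defn} describes the model and fixes notation. In Section \ref{sec:frame} we introduce the frame and rewrite the Hamiltonian, see Proposition \ref{prop:local}. Section \ref{sec:expansion} contains the expansion. From these we deduce:
\begin{itemize}
\item Stability of the gap in every dimension in Section \ref{sec:gap}, see Theorem \ref{thm:gap}.
\item Quantization of the Hall conductance in Section \ref{sec:hall}, see Theorem \ref{thm:hall} and, for Landau levels, Remark \ref{rem:landau}.
\end{itemize}
Two auxiliary lemmata are proven in the appendices.

\section{Preliminaries}\label{sec:defn}

\subsection{The Model in Brief}

Let $\T=(\R/L\Z)^d$ with $d\in\N$ and $L\geq1$, and write $|x-y|$ for the distance on $\T$. We fix a Hermitian line bundle over $\T$ with a smooth unitary connection $\nabla$, whose curvature is the magnetic field. On the space $\h$ of square integrable sections we consider
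\[
h=\sum_{j=1}^dD_j^2+V,\qquad D_j=-i\nabla_j,
\]
with $V$ real and bounded. For a chemical potential $\mu$ and constants $v,g>0$ we assume
\begin{equation}\label{eq:gap}
\Vert V-\mu\Vert_\infty\leq v,\qquad \mathrm{spec}(h)\cap(\mu-g,\mu+g)=\emptyset .
\end{equation}
No translation invariance is required.

The pair potential is a real, symmetric, measurable function $w$ on $\T\times\T$. For some $q>\max\{1,d/2\}$ and $s>d$ we assume
\begin{equation}\label{eq:w1}
\sup_x\int|w(x,y)|^q\dd y\leq1,\qquad |w(x,y)|\leq|x-y|^{-s}\ \text{ for }|x-y|\geq1 .
\end{equation}
We also assume that for some $a_0>0$, all $N$, and almost all $x_1,\dots,x_N\in\T$:
\begin{equation}\label{eq:w2}
\sum_{i<j}w(x_i,x_j)\geq a_0\sum_{i<j}\Big(|w(x_i,x_j)|+1_{|x_i-x_j|\leq1}\Big)-\frac{N}{a_0}.
\end{equation}
For bounded $w$ this is superstability in the sense of Ruelle \cite{Ruelle}.

The Hamiltonian acts on the fermionic Fock space over $\h$, and on $N$ particles it is
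\[
H_\lambda=\sum_{i=1}^N(h_i-\mu)+\lambda\sum_{i<j}w(x_i,x_j).
\]
Replacing $D_j$ by $D_j-\theta_j/L$ defines $h(\theta)$ and $H_\lambda(\theta)$. The $\theta_j$ are fluxes through the holes of the torus, and we allow $\theta\in\C^d$. Multiplication by $\prod_ie^{2\pi i(x_i)_j/L}$ conjugates $H_\lambda(\theta)$ into $H_\lambda(\theta+2\pi e_j)$.

Let $P$ be the spectral projection of $h$ below $\mu$ and $N_F$ its rank. For $\lambda=0$ and $\theta=0$ the ground state is the Slater determinant $\Psi_F$ of $\mathrm{Ran}\,P$, with energy $E_F=\tr\,(h-\mu)P$.

\begin{remark}\label{rem:examples}
Condition \eqref{eq:w2} holds if $w\geq0$ and $w\geq w_0>0$ for $|x-y|\leq r_0$. Indeed, divide $\T$ into equal cubes $\Delta$ of diameter comparable to and at most $\min\{1,r_0\}$, containing $N_\Delta$ points each. The number of pairs at distance at most $1$ is bounded by $C\sum N_\Delta^2\leq C(N+2w_0^{-1}\sum_{i<j}w)$.

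After periodization and normalization, our assumptions thus cover the Yukawa potential for $d=2,3$. For $d=2$ they also cover the Coulomb potential screened by a metallic gate, $|x|^{-1}-(|x|^2+r^2)^{-1/2}$, which has $s=3$.
\end{remark}

\subsection{The Conventions in Detail}

\paragraph{Constants:} We call $d,v,g,q,s,a_0$ the \emph{data}. Positive constants $C,c$ depend only on the data and on the numbers $\gamma<g_1<g$ fixed later. Constants $C_\ell$ may also depend on an upper bound for the window size $\ell$. None of them depends on $L$ or on the connection.

\paragraph{Forms:} Inner products are antilinear in the first entry. We identify operators with their forms and write $\Phi[\Psi]=\Phi(\Psi,\Psi)$. The inequality $|\Phi|\leq K$ means $|\Phi[\Psi]|\leq K[\Psi]$ for all $\Psi$, also when $\Phi$ is not Hermitian.

By Lemma \ref{lem:one} \ref{i_one}, on each $N$-particle space $H_\lambda(\theta)$ is an entire family of type (B) in $(\lambda,\theta)$ with compact resolvent \cite[Chapter VII]{Kato}. For real $\theta$ and $\lambda\geq0$, \eqref{eq:w2} gives $H_\lambda(\theta)\geq\dG(h(\theta)-\mu-\lambda/a_0)$. Hence the lowest $N$-particle energy tends to infinity with $N$, and the spectrum on the whole Fock space is discrete.

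\paragraph{Lattice fermions:} Let $\LL$ be a discrete $d$-dimensional torus with the supremum distance $|\alpha-\beta|$. Put $\langle\alpha-\beta\rangle=1+|\alpha-\beta|$ and $B_\beta=\{\alpha:|\alpha-\beta|\leq2\}$. Suppose that every site carries a set of fermionic modes, and let $\F$ be their Fock space with vacuum $\Omega$. We write $p_\alpha$ for the projection onto the states with the site $\alpha$ empty, and $\F_S$ for the space of states with all sites outside $S$ empty.

The exterior product identifies $\F_S\otimes\F_{\LL\setminus S}$ with $\F$. A form is \emph{localized in $S$} if it preserves the parity of the particle number and acts on the first factor only. For an operator $\Phi$ with this property, $\Phi(u\wedge u')=(\Phi u)\wedge u'$ and $\Phi(u'\wedge u)=u'\wedge\Phi u$ whenever $u'\in\F_{\LL\setminus S}$.

\paragraph{The diagonal part:} For $O\subseteq\LL$ let $1_O$ project onto the states whose non-empty sites are exactly those in $O$. We define the super operator
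\[
\E\Phi=\sum_{O\subseteq\LL}1_O\,\Phi\,1_O .
\]
It preserves inequalities and localization, and it fixes exactly the forms commuting with all $p_\alpha$. If $\Phi\geq0$ is localized in $S$, then only the $2^{|S|}$ patterns in $S$ matter, and the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:pinch}
\Phi\leq2^{|S|}\,\E\Phi .
\end{equation}

The lattice models that we can expand are the following. We put $k=2\cdot5^d+4$.

\begin{definition}\label{def:adm}
Let $g_1,\varepsilon>0$. A finite sum of forms $H_*+\sum_Y\Phi_Y$ is $(g_1,\varepsilon)$-admissible if:
\begin{enumerate}[label={\rm(\alph*)}]
\item $H_*=\sum_\beta H_{*,\beta}$, where $H_{*,\beta}$ is Hermitian, is localized in $B_\beta$, commutes with all $p_\alpha$, and annihilates $\Omega$.
\item $H_*\geq\sum_\alpha K_\alpha$ for some forms $K_\alpha\geq g_1(1-p_\alpha)$.
\item Each $\Phi_Y$ is localized in a set $S_Y$ with $1\leq|S_Y|\leq k$, and there are $\varepsilon_Y>0$ with
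\[
|\Phi_Y|\leq\varepsilon_Y\Big(1+\sum_{\alpha\in S_Y}K_\alpha\Big),\qquad\max_\alpha\sum_{Y:\,\alpha\in S_Y}\varepsilon_Y\leq\varepsilon .
\]
\end{enumerate}
\end{definition}

We call $\max_\alpha\sum_{Y:\alpha\in S_Y}\varepsilon_Y$ the \emph{size} of the family $(\Phi_Y)$. The $\Phi_Y$ need not be Hermitian.

\section{Frame Decompositions}\label{sec:frame}

Fix a non-negative $\mathfrak g\in C_0^\infty((-1,1)^d)$ with $\sum_{\alpha\in\Z^d}\mathfrak g(\cdot-\alpha)^2=1$. Let $\ell\geq1$ be such that $L/\ell\geq8$ is an integer, and let $\LL=(\Z/(L/\ell)\Z)^d$. For $\alpha\in\LL$ we define windows and cells on $\T$ by
\[
\chi_\alpha(x)=\mathfrak g(x/\ell-\alpha),\qquad\Lambda_\alpha=\ell\big(\alpha+[0,1)^d\big).
\]
Let $(\varphi_n)_{n\in\N}$ be an orthonormal eigenbasis of $h$. Put $\omega=|h-\mu|$, so that $\omega\varphi_n=\omega_n\varphi_n$ with $\omega_n\geq g$. Our frame is
\[
\G_{\alpha,n}=\chi_\alpha\varphi_n,\qquad\alpha\in\LL,\ n\in\N .
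\]
Compared with \cite{CHP,CT}, the window is dilated and the magnetic plane waves are replaced by eigenfunctions. It is a Parseval frame because $\sum_{\alpha,n}|\langle\G_{\alpha,n},f\rangle|^2=\sum_\alpha\Vert\chi_\alpha f\Vert^2=\Vert f\Vert^2$. If we identify $\ell^2(\N)$ with $\h$ through $(\varphi_n)$, the coefficient map is the isometry $Jf=(\chi_\alpha f)_{\alpha\in\LL}$.

The usual matrix $J\omega J^*$ of $\omega$ has the blocks $\chi_\alpha\omega\chi_\beta$, which are not small for neighboring sites. We use instead
\[
\M_{\alpha\beta}=\delta_{\alpha\beta}\,\omega-[\omega,\chi_\alpha]\chi_\beta .
\]

\begin{lemma}\label{lem:matrix}
We have $\M J=J\omega$ as forms. For $f,f'$ in the form domain of $\omega$,
\[
\big|\langle f,[\omega,\chi_\alpha]\chi_\beta f'\rangle\big|\leq C\ell^{-1}e^{-c|\alpha-\beta|}\,\Vert\omega^{1/2}f\Vert\,\Vert\omega^{1/2}f'\Vert .
\]
\end{lemma}

\begin{proof}
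Since $\sum_\beta\chi_\beta^2=1$, we have $(\M Jf)_\alpha=\omega\chi_\alpha f-[\omega,\chi_\alpha]f=\chi_\alpha\omega f$.

For the estimate write $\omega=h-\mu-2F$ with $F=(h-\mu)P$. With $u=\chi_\beta f'$,
\[
\langle f,[h,\chi_\alpha]u\rangle=-i\langle Df,(\nabla\chi_\alpha)u\rangle-i\langle(\nabla\chi_\alpha)f,Du\rangle .
\]
This vanishes for $|\alpha-\beta|>1$. Otherwise it has the required bound by $|\nabla\chi_\alpha|\leq C/\ell$ and Lemma \ref{lem:one} \ref{i_one}. By Lemma \ref{lem:one} \ref{ii_one}, the kernel of $[F,\chi_\alpha]\chi_\beta$ is bounded by $C\ell^{-1}|x-y|e^{-c|x-y|}$. It vanishes unless $|x-y|\geq\ell(|\alpha-\beta|-2)$, so the Schur test finishes the proof.
\end{proof}

\subsection{Matrix Representation of the Hamiltonian}

To each frame vector we attach a particle mode $b_{\alpha,n}$ and a hole mode $c_{\alpha,n}$ at the site $\alpha$. All these modes are independent and satisfy the canonical anticommutation relations. On their Fock space $\F$ we put
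\[
G_\alpha=\sum_n\omega_n\big(b_{\alpha,n}^*b_{\alpha,n}+c_{\alpha,n}^*c_{\alpha,n}\big)\geq g(1-p_\alpha),\qquad G=\sum_\alpha G_\alpha .
\]
All forms below are defined on the space $\Q$ of vectors with a bounded number of excitations and $G[\Psi]<\infty$.

We introduce the fields
\[
b_\alpha(x)=\sum_n\varphi_n(x)b_{\alpha,n},\qquad\eta_\alpha(x)=\sum_n(P\G_{\alpha,n})(x)\big(c_{\alpha,n}^*-b_{\alpha,n}\big),\qquad\psi_\alpha=\chi_\alpha b_\alpha+\eta_\alpha,
\]
and $b=\sum_\alpha\chi_\alpha b_\alpha$, $\psi=\sum_\alpha\psi_\alpha$. Thus
\begin{equation}\label{eq:field}
\psi(x)=\sum_{\alpha,n}\Big(\big((1-P)\G_{\alpha,n}\big)(x)\,b_{\alpha,n}+(P\G_{\alpha,n})(x)\,c_{\alpha,n}^*\Big).
\end{equation}
The field $b(x)$ is unbounded but involves only the sites next to $x$. The operators $\eta_\alpha(x)$ anticommute with every $b_{\alpha'}(y)$, and $\Vert\eta_\alpha(x)\Vert\leq2\Vert\chi_\alpha P(x,\cdot)\Vert_{L^2}$. So Lemma \ref{lem:one} \ref{ii_one} gives
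\begin{equation}\label{eq:eta}
\chi_\alpha(x)+\Vert\eta_\alpha(x)\Vert\leq Ce^{-c|\alpha-\beta|},\qquad x\in\Lambda_\beta .
\end{equation}

Let $\overline\M$ be the entrywise conjugate of $\M$ in the indices $(\alpha,n)$, acting on the holes. With $D_\theta=h(\theta)-h=-2L^{-1}\theta\cdot D+L^{-2}\theta\cdot\theta$ we define
\begin{equation}\label{eq:lift}
\begin{aligned}
\widetilde H_\lambda(\theta)[\Psi]=\dG(\M\oplus\overline\M)[\Psi]&+\frac\lambda2\iint w(x,y)\Vert\psi(y)\psi(x)\Psi\Vert^2\dd x\dd y\\
&+\int\big\langle\psi(x)\Psi,(D_\theta\psi)(x)\Psi\big\rangle\dd x .
\end{aligned}
\end{equation}
The estimates in Subsection \ref{sec:local} show in particular that this is finite on $\Q$.

\begin{lemma}\label{lem:lift}
There is an isometry $\J$ from the Fock space over $\h$ into $\F$ with $\J\Psi_F=\Omega$ and the following property. If $\Psi$ is in the $N$-particle form domain and $\Psi'\in\Q$, then $\J\Psi\in\Q$ and
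\begin{equation}\label{eq:intertwine}
\widetilde H_\lambda(\theta)(\Psi',\J\Psi)=\big(H_\lambda(\theta)-E_F\big)(\J^*\Psi',\Psi).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:field} and the Parseval identity, the operators $\psi(f)=\int\overline f\psi$ satisfy the canonical anticommutation relations. Both $\psi((1-P)f)$ and $\psi(Pf)^*$ annihilate $\Omega$. The physical annihilation operators $a(f)$ have the same properties with respect to the cyclic vector $\Psi_F$. Hence there is an isometry with $\J\Psi_F=\Omega$, $\J a(f)=\psi(f)\J$, and $\J a(f)^*=\psi(f)^*\J$. The last relation also gives $\J^*\psi(f)=a(f)\J^*$, so \eqref{eq:intertwine} holds for the two integrals in \eqref{eq:lift}.

Explicitly, $\J$ is the particle-hole transformation followed by a second quantized isometry. It sends a particle in an unoccupied state $\varphi_n$ to a particle in $J\varphi_n$, and a hole in an occupied state $\varphi_n$ to a hole in $\overline{J\varphi_n}$. Both $J$ and $J^*$ are bounded between the one-particle form domains, so $\J$ and $\J^*$ respect the form domains. Each of these excitations adds $\omega_n$ to $\dG(h-\mu)-E_F$. Since $\M J\varphi_n=\omega_nJ\varphi_n$, the identity holds for the first term too.
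\end{proof}

\subsection{Decomposition into Local Terms}\label{sec:local}

We cannot treat the whole interaction as a perturbation, because it grows quadratically in the local number of particles. Its dangerous part, however, does not change which sites are empty, and we place that part in $H_*$.

\begin{proposition}\label{prop:local}
Let $0<g_1<g$ and $0<\varepsilon<1/2$. There are $\ell_0\geq1$ and $\lambda_0,c_0\in(0,1]$, depending only on $g_1$, $\varepsilon$, and the data, such that for $\ell\in[\ell_0,2\ell_0]$, $\lambda\in[0,\lambda_0]$, and $\theta\in\C^d$ with $|\theta|<c_0L$:
\begin{enumerate}[label={\rm(\roman*)}, ref={\rm(\roman*)}]
\item\label{i_local} $\widetilde H_\lambda(\theta)$ is $(g_1,\varepsilon)$-admissible, and only the $\Phi_Y$ depend on $\theta$.
\item\label{ii_local} $\widetilde H_\lambda(\theta)$ is sectorial and closable. On each $N$-particle space and for $\tau>0$,
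\[
e^{-\tau\widetilde H_\lambda(\theta)}\J=\J e^{-\tau(H_\lambda(\theta)-E_F)} .
\]
\item\label{iii_local} Let $\pi_\nu$ project onto the Fock space of the modes with $n\leq\nu$. The restriction $\widetilde H^\nu$ of the form to this space is $(g_1,\varepsilon)$-admissible, and $e^{-\tau\widetilde H^\nu}\pi_\nu\to e^{-\tau\widetilde H_\lambda(\theta)}$ strongly as $\nu\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of \ref{i_local}]
For a function $u$ on $\T\times\T$ define the form
\[
\V(u)[\Psi]=\frac12\iint u(x,y)\Vert b(y)b(x)\Psi\Vert^2\dd x\dd y .
\]
Since $J$ is an isometry, $b$ is the standard field of a tensor factor of $\F$ isomorphic to the Fock space over $\h$. Therefore inequalities for point configurations, such as \eqref{eq:w2}, carry over to the forms $\V(u)$. Let $\zeta_\beta$ be the indicator function of $\{x\in\Lambda_\beta,\ |x-y|\leq\ell\}$ and put
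\[
\V_\beta=\V(\zeta_\beta w),\qquad U_\beta=\V\big(\zeta_\beta(|w|+1_{|x-y|\leq1})\big),\qquad M_\beta=U_\beta+\sum_{\alpha\in B_\beta}G_\alpha .
\]
These forms are localized in $B_\beta$.

\paragraph{Step 1: The unperturbed part.} The number $N_\beta=\int_{\Lambda_\beta}b^*b$ is at most $g^{-1}\sum_{\alpha\in B_\beta}G_\alpha$ by the Cauchy-Schwarz inequality. Divide $\Lambda_\beta$ into at most $C\ell^d$ cubes $\Delta$ of diameter at most $1$. Then
\[
N_\beta^2\leq C\ell^d\sum_\Delta N_\Delta^2\leq C\ell^d(2U_\beta+N_\beta)\leq C\ell^dM_\beta .
\]
Let $w_{\beta\beta'}$ be the restriction of $w$ to the pairs in $\Lambda_\beta\times\Lambda_{\beta'}$ with $|x-y|>\ell$. Since $|w_{\beta\beta'}|\leq C\ell^{-s}\langle\beta-\beta'\rangle^{-s}$, we obtain
\begin{equation}\label{eq:far}
\V(|w_{\beta\beta'}|)\leq C\ell^{d-s}\langle\beta-\beta'\rangle^{-s}(M_\beta+M_{\beta'}).
\end{equation}
We have $\V(w)=\sum_\beta\V_\beta+\sum_{\beta,\beta'}\V(w_{\beta\beta'})$ and $s>d$. So for large $\ell_0$, \eqref{eq:w2} and \eqref{eq:far} give $\sum_\beta\V_\beta\geq\frac{a_0}2\sum_\beta U_\beta-CG$. Now define
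\[
H_{*,\beta}=G_\beta+\lambda\E\V_\beta,\qquad K_\beta=\frac{g_1}gG_\beta+\frac{\lambda a_0}2\E U_\beta .
\]
Applying $\E$ to the last inequality shows that (a) and (b) of Definition \ref{def:adm} hold for small $\lambda_0$. By \eqref{eq:pinch},
\begin{equation}\label{eq:K}
G_\beta+\lambda U_\beta\leq CK_\beta,\qquad\lambda M_\beta\leq C\sum_{\alpha\in B_\beta}K_\alpha .
\end{equation}
The remaining steps split $\widetilde H_\lambda(\theta)-H_*$ into families of local terms and bound their sizes.

\paragraph{Step 2: Hopping and distant pairs.} The form $\dG(\M\oplus\overline\M)-G$ is a sum of terms localized in pairs $\{\alpha,\beta\}$. By Lemma \ref{lem:matrix} they are bounded by $C\ell^{-1}e^{-c|\alpha-\beta|}(G_\alpha+G_\beta)$, so this family has size at most $C\ell^{-1}$. The terms $\lambda\V(w_{\beta\beta'})$ are localized in $B_\beta\cup B_{\beta'}$. By \eqref{eq:far} and \eqref{eq:K} they form a family of size at most $C\ell^{d-s}$.

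\paragraph{Step 3: Close pairs.} We estimate $\lambda(\V_\beta-\E\V_\beta)$. Write $b(y)b(x)=A^\circ(x,y)+A'(x,y)$ with
\[
A^\circ(x,y)=\sum_{\alpha,\alpha'}\chi_{\alpha'}(y)\chi_\alpha(x)\,(1-p_\alpha)(1-p_{\alpha'})\,b_{\alpha'}(y)b_\alpha(x).
\]
Each term vanishes unless $\alpha$ and $\alpha'$ are non-empty both before and after it acts. Thus $A^\circ$ commutes with all $p_\alpha$.

In $A'$ one of the two sites is left empty. The vector $p_\alpha b_{\alpha'}(y)b_\alpha(x)\Psi$ depends only on the component of $\Psi$ with at most two particles at $\alpha$. Each of these particles acts on the particles at $\alpha'$ through a potential $|w(x,\cdot)|\leq C\omega$, see Lemma \ref{lem:one} \ref{i_one}. Hence, also when $\alpha=\alpha'$,
\[
\iint|w(x,y)|\,\Vert p_\alpha b_{\alpha'}(y)b_\alpha(x)\Psi\Vert^2\dd x\dd y\leq CG_{\alpha'}[\Psi].
\]
The same holds with the two sites exchanged. It follows that
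\[
R_\beta[\Psi]:=\frac12\iint\zeta_\beta|w|\,\Vert A'\Psi\Vert^2\leq C\sum_{\alpha\in B_\beta}G_\alpha[\Psi].
\]

Let $\V_\beta^\circ$ be $\V_\beta$ with $b(y)b(x)$ replaced by $A^\circ(x,y)$. The Cauchy-Schwarz inequality and \eqref{eq:K} give
\[
\lambda|\V_\beta-\V_\beta^\circ|\leq\sqrt\lambda\,(\lambda U_\beta+2R_\beta)\leq C\sqrt\lambda\sum_{\alpha\in B_\beta}K_\alpha .
\]
The map $\E$ fixes $\V_\beta^\circ$ and every $K_\alpha$, so $\lambda|\E\V_\beta-\V_\beta^\circ|$ has the same bound. The family $\lambda(\V_\beta-\E\V_\beta)$ therefore has size at most $C\sqrt\lambda$.

\paragraph{Step 4: Terms involving the Fermi sea.} We have $\psi(y)\psi(x)=b(y)b(x)+\sum_{\alpha,\alpha'}A_{\alpha\alpha'}(x,y)$, where
\[
A_{\alpha\alpha'}(x,y)=\eta_{\alpha'}(y)\chi_\alpha(x)b_\alpha(x)-\eta_\alpha(x)\chi_{\alpha'}(y)b_{\alpha'}(y)+\eta_{\alpha'}(y)\eta_\alpha(x).
\]
Each summand contains at most one unbounded field. For $x\in\Lambda_\beta$ we have $1_{\Lambda_{\beta'}}|w(x,\cdot)|\leq C\langle\beta-\beta'\rangle^{-s}\omega$, and the integral of $|w|$ over $\Lambda_\beta\times\Lambda_{\beta'}$ is at most $C_\ell\langle\beta-\beta'\rangle^{-s}$. With \eqref{eq:eta} this gives
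\[
\iint_{\Lambda_\beta\times\Lambda_{\beta'}}|w|\,\Vert A_{\alpha\alpha'}\Psi\Vert^2\leq C_\ell\langle\beta-\beta'\rangle^{-s}e^{-c|\alpha-\beta|-c|\alpha'-\beta'|}(1+G_\alpha+G_{\alpha'})[\Psi].
\]
By \eqref{eq:far} and the definition of $U_\beta$ we also have
\[
\lambda\iint_{\Lambda_\beta\times\Lambda_{\beta'}}|w|\,\Vert b(y)b(x)\Psi\Vert^2\leq C\langle\beta-\beta'\rangle^{-s}\lambda(M_\beta+M_{\beta'})[\Psi].
\]

Expand the square in \eqref{eq:lift}, remove $\lambda\V(w)$, and split the integral into the sets $\Lambda_\beta\times\Lambda_{\beta'}$. Each remaining term pairs some $A_{\alpha\alpha'}\Psi$ with $b(y)b(x)\Psi$ or with some $A_{\alpha''\alpha'''}\Psi$. It is localized in the union of $B_\beta$, $B_{\beta'}$, and at most four further sites. By the Cauchy-Schwarz inequality and \eqref{eq:K}, it obeys the bound in (c) with
\[
\varepsilon_Y=C_\ell\sqrt\lambda\,\langle\beta-\beta'\rangle^{-s}e^{-c|\alpha-\beta|-c|\alpha'-\beta'|},
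\]
times $e^{-c|\alpha''-\beta|-c|\alpha'''-\beta'|}$ in the second case. These weights are summable when any one index is held fixed. The family thus has size at most $C_\ell\sqrt\lambda$.

\paragraph{Step 5: The fluxes.} We have $\Vert D_j\eta_\alpha(x)\Vert\leq2\Vert\chi_\alpha(D_jP)(x,\cdot)\Vert_{L^2}$. So Lemma \ref{lem:one} yields
\[
\int_{\Lambda_\beta}\Big(\Vert\psi_\alpha(x)\Psi\Vert^2+\Vert D\psi_\alpha(x)\Psi\Vert^2\Big)\dd x\leq C_\ell e^{-c|\alpha-\beta|}(1+G_\alpha)[\Psi].
\]
Hence the terms $\int_{\Lambda_\beta}\langle\psi_\alpha\Psi,D_\theta\psi_{\alpha'}\Psi\rangle$ form a family of size at most $C_\ell c_0$.

Altogether the size is at most $C(\ell^{-1}+\ell^{d-s})+C_\ell(\sqrt\lambda+c_0)$. We first choose $\ell_0$ large, and then $\lambda_0$ and $c_0$ small.
\end{proof}

\begin{proof}[Proof of \ref{ii_local} and \ref{iii_local}]
The form $K=\sum_\alpha K_\alpha$ conserves the number of excitations, and for a fixed number it is comparable with $G$. So it is closable, and $\bigcup_\nu\mathrm{Ran}\,\pi_\nu$ is a core. We have $K\leq H_*\leq CK$ and $|\sum_Y\Phi_Y|\leq\varepsilon(|\LL|+K)$. Thus $\widetilde H_\lambda(\theta)$ is sectorial, with a form norm equivalent to that of $K$.

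By \eqref{eq:intertwine}, $\J$ maps the $N$-particle operator domain of $H_\lambda(\theta)-E_F$ into the operator domain of $\widetilde H_\lambda(\theta)$ and intertwines the two operators. It therefore intertwines their resolvents and their semigroups.

Restriction to $\mathrm{Ran}\,\pi_\nu$ preserves every condition in Definition \ref{def:adm}. For large $z>0$ the form $\widetilde H_\lambda(\theta)+z$ is coercive, so by C\'ea's lemma the Galerkin approximations $(\widetilde H^\nu+z)^{-1}\pi_\nu$ converge strongly to its inverse. The real parts of the $\widetilde H^\nu$ have a common lower bound, and the Trotter-Kato theorem \cite[Chapter IX]{Kato} gives convergence of the semigroups.
\end{proof}

\section{Expansion of the Semigroup}\label{sec:expansion}

In this section every site carries finitely many modes. No estimate depends on their number.

\begin{proposition}\label{prop:expansion}
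Let $0<\gamma<g_1$. There are $\tau>0$ and $\varepsilon\in(0,1/2)$, depending only on $d,\gamma,g_1$, with the following property. Let $H^{(1)},\dots,H^{(m)}$ be $(g_1,\varepsilon)$-admissible and differ only in the $\Phi_Y$. Put $T_t=e^{-\tau H^{(t)}}$, $T=T_m\cdots T_1$, and $Z=\langle\Omega,T\Omega\rangle$. Then:
\begin{enumerate}[label={\rm(\roman*)}, ref={\rm(\roman*)}]
\item\label{i_exp} $|Z|\geq2^{-(m+1)|\LL|}$, and for $1\leq t<m$,
\[
2^{-|\LL|}|Z|\leq\big|\langle\Omega,T_m\cdots T_{t+2}\Omega\rangle\langle\Omega,T_{t-1}\cdots T_1\Omega\rangle\big|\leq2^{|\LL|}|Z| .
\]
\item\label{ii_exp} $\Vert T\Vert\leq C^{|\LL|}|Z|$.
\item\label{iii_exp} For all unit vectors $\Psi_1,\Psi_2$,
\[
\big|\det\big(\langle\Psi_i,T\Psi_j\rangle\big)_{i,j=1,2}\big|\leq C^{|\LL|}e^{-\gamma\tau m}|Z|^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\vartheta\in(0,1/2)$ with $g_2:=(1-2\vartheta)g_1>\gamma$, and let $\varepsilon\leq\vartheta$.

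\paragraph{One time step.} This part follows the idea of \cite{Yarotsky}. For a set $I$ of indices $Y$ and $z\in\C^I$ put $S(I)=\bigcup_{Y\in I}S_Y$ and
\[
T_I(z)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\exp\Big(-\tau\Big(H_*+\sum_{Y\in I'}z_Y\Phi_Y\Big)\Big).
\]
All operators here commute with $p_\alpha$ for $\alpha\notin S(I)$. For $O\subseteq\LL\setminus S(I)$ define
\[
T_{I,O}(z)=T_I(z)\prod_{\alpha\in O}(1-p_\alpha)\prod_{\alpha\notin O\cup S(I)}p_\alpha,\qquad T_{I,O}=T_{I,O}(1,\dots,1).
\]
We put $T_{I,O}=0$ if $O$ meets $S(I)$. By inclusion and exclusion, $e^{-\tau(H_*+\sum\Phi_Y)}=\sum_{I,O}T_{I,O}$. Note that $T_{\emptyset,\emptyset}$ is the projection onto $\Omega$.

Let $\deg(\alpha)$ be the number of $Y\in I$ with $\alpha\in S_Y$, and put
\[
d_Y=\sum_{\alpha\in S_Y}\deg(\alpha),\qquad \rho_Y=1+\frac{\vartheta}{\varepsilon_Yd_Y}.
\]
For every $\alpha$, the sum of $\rho_Y\varepsilon_Y$ over the $Y\in I$ with $\alpha\in S_Y$ is at most $2\vartheta$. So for $|z_Y|\leq\rho_Y$,
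\[
\mathrm{Re}\Big(H_*+\sum_{Y\in I'}z_Y\Phi_Y\Big)\geq(1-2\vartheta)\sum_\alpha K_\alpha-2\vartheta|I|\geq g_2\sum_\alpha(1-p_\alpha)-2\vartheta|I| .
\]
On this polydisc we thus have $\Vert T_{I,O}(z)\Vert\leq(2e^{2\vartheta\tau})^{|I|}e^{-g_2\tau|O|}$. The function $T_{I,O}(z)$ is entire and vanishes when any $z_Y$ does. The Schwarz lemma in each variable gives
\begin{equation}\label{eq:slice}
\Vert T_{I,O}\Vert\leq e^{-g_2\tau|O|}\prod_{Y\in I}\frac{2e^{2\vartheta\tau}}{\vartheta}\,\varepsilon_Yd_Y .
\end{equation}
Letting the radii $\rho_Y$ depend on $I$ is what allows merely summable $\varepsilon_Y$.

\paragraph{Configurations.} An \emph{element} at time $t\in\{1,\dots,m\}$ is a pair $e=(\alpha,t)$ or $e=(Y,t)$. Its \emph{support} is $S'\times\{t-1,t\}$, where $S'$ consists of the sites within distance $2$ of $\alpha$, respectively of $S_Y$. Supports lie in $\Sigma_0=\LL\times\{0,\dots,m\}$ and have at most $k_1=2\cdot5^dk$ points. The \emph{weight} $\varepsilon_e$ is $e^{-g_2\tau}$, respectively $2\vartheta^{-1}e^{2\vartheta\tau}\varepsilon_Y$. The elements whose support contains a given point have total weight at most
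\[
\delta=2\cdot5^d\big(e^{-g_2\tau}+2\vartheta^{-1}e^{2\vartheta\tau}\varepsilon\big).
\]
Let $C_1$ be the constant of Lemma \ref{lem:count}. Since $g_2>\gamma$, we can choose first $\tau$ and then $\varepsilon$ so that
\begin{equation}\label{eq:small}
2\cdot4^{k_1}C_1\delta\leq\min\{e^{-\gamma\tau},1/5\}.
\end{equation}

A \emph{configuration} $X$ is a set of elements. Its support is the union of their supports, and its components are defined by linking elements with intersecting supports. At each time $X$ specifies a pair $(I_t,O_t)$. Let $A(X)=T_{I_m,O_m}\cdots T_{I_1,O_1}$, where the factor at time $t$ is formed from $H^{(t)}$. By \eqref{eq:slice},
\[
T=\sum_XA(X),\qquad\Vert A(X)\Vert\leq W(X),
\]
with $W$ as in Lemma \ref{lem:count}.

\paragraph{Factorization.} Let $X',X''$ have disjoint supports. Suppose that $\Psi=\Omega$ or that $X''$ has no element at time $1$. We claim that
\begin{equation}\label{eq:factor}
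A(X'\cup X'')\Psi=A(X')\Psi\wedge A(X'')\Omega .
\end{equation}
Put $S_t'=O_t'\cup S(I_t')$ and define $S_t''$ likewise. No $B_\beta$ meets both sets, and $H_{*,\beta}$ vanishes on $\F_S$ if $B_\beta$ misses $S$. So on $\F_{S_t'}\wedge\F_{S_t''}$, each Hamiltonian occurring at time $t$ is a sum of two even operators, one acting on each factor. The exponentials and the alternating sums then factorize:
\[
T_{I_t'\cup I_t'',O_t'\cup O_t''}(u'\wedge u'')=T_{I_t',O_t'}u'\wedge T_{I_t'',O_t''}u'',\qquad u'\in\F_{S_t'},\ u''\in\F_{S_t''}.
\]
The two new factors lie in the same spaces. The next step begins by projecting onto $\F_{S_{t+1}'\cup S_{t+1}''}$. As $S_t'\cap S_{t+1}''=S_t''\cap S_{t+1}'=\emptyset$, this projects the first factor onto $\F_{S_{t+1}'}$ and the second onto $\F_{S_{t+1}''}$. Induction on $t$ proves \eqref{eq:factor}.

\paragraph{Proof of \ref{i_exp}.} For $\Sigma\subseteq\Sigma_0$ let $Z(\Sigma)$ be the sum of $\langle\Omega,A(X)\Omega\rangle$ over all $X$ supported in $\Sigma$. Then $Z(\emptyset)=1$ and $Z(\Sigma_0)=Z$. We use the classical induction for polymer models, cf.\ \cite{GK}, to show
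\begin{equation}\label{eq:ratio}
\tfrac12|Z(\Sigma\setminus\{x\})|\leq|Z(\Sigma)|\leq2|Z(\Sigma\setminus\{x\})|,\qquad x\in\Sigma .
\end{equation}
By \eqref{eq:factor},
\[
Z(\Sigma)-Z(\Sigma\setminus\{x\})=\sum_{\substack{X\text{ connected}\\ x\in\supp X\subseteq\Sigma}}\langle\Omega,A(X)\Omega\rangle\,Z(\Sigma\setminus\supp X).
\]
If \eqref{eq:ratio} holds for smaller sets, then $|Z(\Sigma\setminus\supp X)|\leq2^{k_1|X|}|Z(\Sigma\setminus\{x\})|$. By Lemma \ref{lem:count} and \eqref{eq:small}, the modulus of the sum is at most $|Z(\Sigma\setminus\{x\})|$ times $2\sum_{r\geq1}5^{-r}=1/2$. This proves \eqref{eq:ratio}.

Removing all points of $\Sigma_0$ gives the lower bound for $|Z|$. Removing the layer $\LL\times\{t\}$ forbids exactly the elements at the times $t$ and $t+1$. This replaces $T_t$ and $T_{t+1}$ by the projection onto $\Omega$, and gives the other two bounds.

\paragraph{Proof of \ref{ii_exp}.} Let $B=\LL\times\{0,m\}$, and call a configuration \emph{rooted} if the support of each component meets $B$. If the support of $X''$ misses $B$, then $A(X'')\Omega$ is a multiple of $\Omega$. So \eqref{eq:factor} gives
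\[
T=\sum_{X\text{ rooted}}A(X)\,Z\big(\Sigma_0\setminus(B\cup\supp X)\big).
\]
By \eqref{eq:ratio} and Lemma \ref{lem:count}, $\Vert T\Vert\leq4^{|B|}|Z|\sum_{r\geq0}(2^{k_1}C_1\delta)^r$.

\paragraph{Proof of \ref{iii_exp}.} We use the familiar device of exchanging parts of two copies of the system. The determinant is the sum over all pairs $(X^1,X^2)$ of
\begin{equation}\label{eq:det}
\langle\Psi_1,A(X^1)\Psi_1\rangle\langle\Psi_2,A(X^2)\Psi_2\rangle-\langle\Psi_1,A(X^1)\Psi_2\rangle\langle\Psi_2,A(X^2)\Psi_1\rangle .
\end{equation}
We regard a pair as one configuration whose elements carry a label $1$ or $2$. Components are formed without regard to the labels.

Suppose no component meets both $\LL\times\{0\}$ and $\LL\times\{m\}$. Write $X^i=X_-^i\cup X_+^i$, where $X_-^i$ collects the elements in components meeting $\LL\times\{0\}$. Then $X_+^i$ has no element at time $1$, and $X_-^i$ has none at time $m$. By \eqref{eq:factor},
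\[
\langle\Psi',A(X^i)\Psi\rangle=\langle\Psi',A(X_+^i)\Omega\rangle\langle\Omega,A(X_-^i)\Psi\rangle .
\]
Exchanging $X_-^1$ and $X_-^2$ is an involution on these pairs, and it changes the sign of \eqref{eq:det}. Their total contribution is therefore zero.

In every other pair, the union $X$ of the components meeting $B$ has an element at each time, so $|X|\geq m$. Summing over the remaining components produces the factor $Z(\Sigma_0\setminus(B\cup\supp X))^2$. We apply Lemma \ref{lem:count} to labeled elements, which replaces $\delta$ by $2\delta$. Since merging the two copies only increases degrees, the modulus of the determinant is at most
\[
2\cdot8^{|B|}|Z|^2\sum_{r\geq m}(2\cdot4^{k_1}C_1\delta)^r .
\]
Now use \eqref{eq:small}.
\end{proof}

\section{Stability of the Spectral Gap}\label{sec:gap}

\begin{theorem}\label{thm:gap}
Assume \eqref{eq:gap}, \eqref{eq:w1}, and \eqref{eq:w2}, and let $0<\gamma<g$. There are $\lambda_0,L_0>0$, depending only on $\gamma$ and the data, such that the following holds for $L\geq L_0$, $0\leq\lambda\leq\lambda_0$, and $\theta\in\R^d$.

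The lowest eigenvalue $E_0$ of $H_\lambda(\theta)$ on Fock space is simple, its eigenvector has $N_F$ particles, and the rest of the spectrum lies in $[E_0+\gamma,\infty)$.
\end{theorem}

\begin{proof}
Let $g_1=(\gamma+g)/2$. Take $\tau,\varepsilon$ from Proposition \ref{prop:expansion} and then $\ell_0,\lambda_0,c_0$ from Proposition \ref{prop:local}. Choose $L_0\geq8\ell_0$ with $c_0L_0>4\pi\sqrt d$, and put $\ell=L/\lfloor L/\ell_0\rfloor$.

Write $T(\theta)=e^{-\tau(H_\lambda(\theta)-E_F)}$. Proposition \ref{prop:expansion} applies to the restrictions $\widetilde H^\nu$, and its inequalities survive the strong limit $\nu\to\infty$. By Proposition \ref{prop:local} \ref{ii_local} they hold for every product
\begin{equation}\label{eq:product}
T(\theta^{(m)})\cdots T(\theta^{(1)}),\qquad\theta^{(t)}\in\C^d,\quad|\theta^{(t)}|<c_0L,
\end{equation}
on vectors with a bounded number of particles, with $\Psi_F$ in place of $\Omega$.

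By gauge covariance we may assume $\theta\in[-\pi,\pi]^d$. Let $E_0\leq E_1$ be the two lowest eigenvalues, counted with multiplicity. Choose orthonormal eigenvectors $\Psi_0,\Psi_1$ with definite particle numbers. For $T(\theta)^m$ we have $0<Z\leq e^{-m\tau(E_0-E_F)}$, so Proposition \ref{prop:expansion} \ref{iii_exp} gives
\[
e^{-m\tau(E_0+E_1)}\leq C^{|\LL|}e^{-\gamma\tau m}e^{-2m\tau E_0}.
\]
Letting $m\to\infty$ at fixed $L$ yields $E_1-E_0\geq\gamma$.

Proposition \ref{prop:expansion} \ref{ii_exp} gives $1\leq C^{|\LL|}\langle\Psi_F,e^{-m\tau(H_\lambda(\theta)-E_0)}\Psi_F\rangle$, and in the limit
\begin{equation}\label{eq:overlap}
\langle\Psi_F,\Psi_0\rangle\neq0 .
\end{equation}
Hence $\Psi_0$ has $N_F$ particles. Note that this argument proves \eqref{eq:overlap} for all real $\theta$ with $|\theta|<c_0L$.
\end{proof}

\begin{remark}
Some stability assumption is necessary for $d\geq3$. If $w\leq0$ is bounded away from zero near the diagonal, then $N$ particles in a fixed small ball gain an energy of order $\lambda N^2$ at a kinetic cost of order $N^{1+2/d}$. In that case $H_\lambda$ is unbounded below for every $\lambda>0$.
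\end{remark}

\section{Quantization of the Hall Conductance}\label{sec:hall}

Let $d=2$ and let $\Pi(\theta)$ be the ground state projection from Theorem \ref{thm:gap}. The Kubo formula identifies the Hall conductance, in units of the conductance quantum, with $2\pi\kappa_\lambda(\theta)$ \cite{NTW,AS,HM}, where
\[
\kappa_\lambda(\theta)=i\,\tr\big(\Pi(\theta)[\partial_1\Pi(\theta),\partial_2\Pi(\theta)]\big).
\]
This function is smooth and $2\pi\Z^2$-periodic. For $\lambda=0$ it equals $i\,\tr(P(\theta)[\partial_1P(\theta),\partial_2P(\theta)])$, with $P(\theta)$ the Fermi projection of $h(\theta)$. The Chern number of the free system is the integer
\[
\mathrm{Ch}(P)=\frac1{2\pi}\int_{[-\pi,\pi]^2}\kappa_0(\theta)\dd\theta .
\]

\begin{theorem}\label{thm:hall}
Under the assumptions of Theorem \ref{thm:gap} with $d=2$, there are $C,c>0$, depending only on $\gamma$ and the data, such that
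\[
\big|2\pi\kappa_\lambda(\theta)-\mathrm{Ch}(P)\big|\leq Ce^{-cL}
\]
for all $L\geq L_0$, $0\leq\lambda\leq\lambda_0$, and $\theta\in\R^2$.
\end{theorem}

\begin{proof}
We compute the mean of $\kappa_\lambda$, and then show that $\kappa_\lambda$ has a bounded holomorphic extension to a ball with radius proportional to $L$.

\paragraph{The mean.} As in \cite{NTW,AS}, the gauge transformations glue the lines $\mathrm{Ran}\,\Pi(\theta)$ into a line bundle over $\R^2/2\pi\Z^2$, with Chern number $\frac1{2\pi}\int\kappa_\lambda$. By Theorem \ref{thm:gap} and analytic perturbation theory on $N_F$ particles, this integer is continuous in $\lambda\in[0,\lambda_0]$. So the mean of $2\pi\kappa_\lambda$ is $\mathrm{Ch}(P)$.

\paragraph{The extension.} For $\theta,\theta'\in\C^2$ with $|\theta|,|\theta'|<c_0L$ define
\[
f_m(\theta',\theta)=\frac{\langle\Psi_F,T(\theta')^mT(\theta)^m\Psi_F\rangle}{\langle\Psi_F,T(\theta')^{m-1}\Psi_F\rangle\,\langle\Psi_F,T(\theta)^{m-1}\Psi_F\rangle}.
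\]
We apply Proposition \ref{prop:expansion} \ref{i_exp} to the products \eqref{eq:product}. It shows that $f_m$ is holomorphic, has no zeros, and satisfies $\big|\log|f_m|\big|\leq|\LL|\leq L^2$. Thus $f_m$ has a holomorphic logarithm. By the interior estimates for its harmonic real part, the second derivatives of $\log f_m$ are bounded by $CL^2/(c_0L)^2$ for $|\theta|,|\theta'|<c_0L/2$. Hence the holomorphic functions
\[
\kappa^{(m)}(\theta)=i\big(\partial_{\theta_1'}\partial_{\theta_2}-\partial_{\theta_2'}\partial_{\theta_1}\big)\log f_m(\theta',\theta)\Big|_{\theta'=\theta}
\]
are bounded on $|\theta|<c_0L/2$, uniformly in $m$ and $L$.

Fix a real point of this ball. There the top eigenvalue of $T(\theta)$ on $N_F$ particles is simple and isolated. By analytic perturbation theory, $e^{m\tau(E_0(\theta)-E_F)}T(\theta)^m\to\Pi(\theta)$ uniformly in a complex neighborhood, which may depend on $L$. Factors depending only on $\theta$ or only on $\theta'$ do not affect $\kappa^{(m)}$. So in the limit $m\to\infty$ we may replace $f_m$ by $\langle\Psi_F,\Pi(\theta')\Pi(\theta)\Psi_F\rangle$, which is non-zero near our point by \eqref{eq:overlap}.

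For real arguments, this function equals $\langle\Psi_0(\theta'),\Psi_0(\theta)\rangle$ up to factors of the same kind, where $\Psi_0(\theta)$ is a smooth local choice of normalized ground states. Since
\[
\partial_{\theta_i'}\partial_{\theta_j}\log\langle\Psi_0(\theta'),\Psi_0(\theta)\rangle\Big|_{\theta'=\theta}=\langle\partial_i\Psi_0,(1-\Pi)\partial_j\Psi_0\rangle=\tr(\Pi\,\partial_i\Pi\,\partial_j\Pi),
\]
we get $\kappa^{(m)}\to\kappa_\lambda$ at real points. By Montel's theorem, $\kappa_\lambda$ extends holomorphically to $|\theta|<c_0L/2$ with $|\kappa_\lambda|\leq C$.

\paragraph{The Fourier coefficients.} By the identity theorem, the extension satisfies $\kappa_\lambda(\theta+2\pi e_j)=\kappa_\lambda(\theta)$ whenever both points lie in the ball. Let $n\in\Z^2\setminus\{0\}$. In the integral of $e^{-in\cdot\theta}\kappa_\lambda(\theta)$ over $[-\pi,\pi]^2$ we may therefore shift $\theta$ by $-i(c_0L/4)\,n/|n|$. The choice of $L_0$ keeps the contour inside the ball. So the $n$-th Fourier coefficient is at most $Ce^{-c_0L|n|/4}$, and summing over $n\neq0$ proves the theorem.
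\end{proof}

\begin{remark}\label{rem:landau}
The basic example is a constant field $B>0$ with $BL^2\in2\pi\N$, and any impurity potential with $\Vert V\Vert_\infty\leq v_0<B$. The spectrum of $h(\theta)$ lies within $v_0$ of the Landau levels $B,3B,5B,\dots$. For $\nu\in\N$ and $\mu=2\nu B$, \eqref{eq:gap} thus holds with $g=B-v_0$. Deforming $V$ to $0$ gives $N_F=\nu BL^2/2\pi$ and the familiar value $\mathrm{Ch}(P)=\pm\nu$, with the sign fixed by the orientation.

For the screened Coulomb potentials of Remark \ref{rem:examples}, Theorems \ref{thm:gap} and \ref{thm:hall} therefore prove the integer quantum Hall effect at filling $\nu$. The mixing of all Landau levels is included, and the range of couplings does not depend on the volume.
\end{remark}

\begin{remark}
We used $s>d$ and a true spectral gap of $h$. The unscreened Coulomb tail, Fermi energies in a mobility gap, and fractional fillings are not covered.
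\end{remark}

\appendix

\section{One-particle Estimates}

The following facts are standard. We include the proof to show that the constants depend only on the data.

\begin{lemma}\label{lem:one}
Let $F=(h-\mu)P$. Then:
\begin{enumerate}[label={\rm(\roman*)}, ref={\rm(\roman*)}]
\item\label{i_one} $C^{-1}\omega\leq D^*D+1\leq C\omega$. Uniformly in $x$, the potential $|w(x,\cdot)|$ is infinitesimally form bounded with respect to $D^*D$, and $|w(x,\cdot)|\leq C\omega$.
\item\label{ii_one} $|P(x,y)|+|F(x,y)|\leq Ce^{-c|x-y|}$ and $\int e^{c|x-y|}|(DP)(x,y)|^2\dd x\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:gap}. By H\"older's inequality, $\int|w(x,\cdot)||f|^2\leq\Vert f\Vert_{2q/(q-1)}^2$. This exponent is subcritical. So the Gagliardo-Nirenberg inequality on cubes of side between $1$ and $2$, together with the diamagnetic inequality $|\nabla|f||\leq|Df|$, gives the rest of \ref{i_one}.

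For \ref{ii_one} we use the argument of Combes and Thomas \cite{CoTh}. Let $r=|\cdot-y|$. The form $e^{cr}he^{-cr}-h$ is bounded by $Cc(D^*D+1)$. Choose a contour of bounded length around the spectrum below $\mu$, at distance at least $g/2$ from $\mathrm{spec}(h)$. For small $c$ the conjugated resolvent is bounded on it. Hence $\Vert e^{cr}u(h-\mu)Pe^{-cr}\Vert\leq C$ for $u(z)=e^{2z}$ and for $u(z)=ze^{2z}$. Domination by the scalar heat kernel \cite{HSU} gives $|e^{-(h-\mu)}(x,x')|\leq Ce^{-|x-x'|^2/8}$. Multiplying $u(h-\mu)P$ by $e^{-(h-\mu)}$ on both sides yields the two pointwise bounds.

Finally, $f=P(\cdot,y)$ solves $(h-\mu)f=F(\cdot,y)$. Testing with $e^{2c'r}f$ for a smaller constant $c'$ gives $\Vert e^{c'r}Df\Vert^2\leq C+C\Vert e^{c'r}Df\Vert$, which proves the last bound.
\end{proof}

\section{Counting Configurations}

\begin{lemma}\label{lem:count}
Consider finitely many elements $e$, with supports $S_e$ of at most $k_1$ points and weights $\varepsilon_e\geq0$. Assume $\sum_{e:\,x\in S_e}\varepsilon_e\leq\delta$ for every point $x$. For a set $X$ of elements put
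\[
\deg_X(x)=\#\{e\in X:x\in S_e\},\qquad W(X)=\prod_{e\in X}\Big(\varepsilon_e\sum_{x\in S_e}\deg_X(x)\Big).
\]
Let $B$ be a set of points and $r\geq0$. The sum of $W(X)$ over the $X$ with $r$ elements, all of whose components meet $B$, is at most $2^{|B|}(C_1\delta)^r$, where $C_1=2^{k_1+2}e^{k_1}k_1$.
\end{lemma}

\begin{proof}
Expanding the product amounts to choosing an \emph{owner} $o(e)\in S_e$ for each $e\in X$. Let $n_x$ be the number of elements owned by $x$. Since $t^n\leq n!\,e^t$ and $\sum_x\deg_X(x)\leq k_1r$,
\[
W(X)\leq e^{k_1r}\sum_o\prod_xn_x!\prod_{e\in X}\varepsilon_e .
\]

We encode $(X,o)$ by an exploration, using fixed orderings of all points and all elements. Start with a queue consisting of $B$. To process a point $x$, go through the unlisted $e\in X$ with $x\in S_e$. List $e$ at $x$ if $o(e)=x$ or if $o(e)$ has never entered the queue. Each time an element is listed, immediately append the new points of its support to the queue.

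An element which is passed over has an owner in the queue, and it is listed at the latest when that owner is processed. Since every component meets $B$, each element is listed exactly once. Let $l_x$ elements be listed at $x$. An element owned by $x$ and listed elsewhere is the one that brought $x$ into the queue, so there is at most one. Therefore $n_x!\leq(l_x+1)!\leq2^{l_x}l_x!$.

The successive lists, as sets of pairs $(e,o(e))$, determine $(X,o)$. The point being processed is determined by the earlier lists. At a given point, the lists of length $l$ have total weight at most $(k_1\delta)^l/l!$, which cancels the factor $l!$ above. At most $|B|+k_1r$ points are processed, so there are at most $2^{|B|+(k_1+1)r}$ sequences of lengths with sum $r$. Multiplying these bounds proves the lemma.
\end{proof}

\end{document}
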